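# Contingency tables at every density: the Canfield–McKay conjecture for large tables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a complete asymptotic expansion for the number of $m\times n$ nonnegative integer matrices with constant row and column sums, uniformly over all shapes and densities. This proves the Canfield–McKay conjecture for all but finitely many pairs $(m,n)$ and determines the volume of the Birkhoff polytope to all orders. For irregular margins, we extend the Barvinok–Hartigan formula to all orders and to polynomially sparse and polynomially oblong tables. The main tool is a local limit theorem in growing dimension.

## 1. Introduction

Let $m,s,n,t$ be positive integers with $ms=nt$, and put $\lambda=s/n=t/m$. Let $M$ count the $m\times n$ nonnegative integer matrices with row sums $s$ and column sums $t$. Good's estimate for $M$ is
$$G=\binom{n+s-1}{s}^m\binom{m+t-1}{t}^n\Big/\binom{mn+\lambda mn-1}{\lambda mn}.$$
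Canfield and McKay [2, Conjecture 1] defined $\Delta$ by
$$M=G\,\Big(1+\frac1m\Big)^{\frac{m-1}2}\Big(1+\frac1n\Big)^{\frac{n-1}2}\exp\Big(-\frac12+\frac{\Delta}{m+n}\Big)$$
and conjectured that $0<\Delta<2$ always holds.

### Previous results

For fixed $m$ and $t$, the classical local limit theorem applies. When both dimensions grow, the best formulas I know of are the following.

* Canfield and McKay [2] proved $M=G\exp(\frac12+O(n^{-b}))$ when $\frac{(1+2\lambda)^2}{4\lambda(1+\lambda)}(1+\frac{5m}{6n}+\frac{5n}{6m})\le a\log n$ and $a+b<\frac12$. From this they obtained the volume of the Birkhoff polytope $\mathcal B_n$ with relative error $O(n^{-1/2+\varepsilon})$ [1].
* Greenhill and McKay [3] treated arbitrary margins with total $N$, provided the largest row sum times the largest column sum is $o(N^{2/3})$.
* Barvinok and Hartigan [4] treated "smooth" margins, with relative error $o(1)$, when $m\asymp n$ and the density is bounded below.

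Even for $m=n$, these results leave out line sums between about $\sqrt n$ and $n/\log n$. The cases of the conjecture recorded in [2] are $m=n\le9$, several thousand small instances, and large tables with $st=o((mn)^{1/5})$.

### New results

Put $\sigma^2=\lambda(1+\lambda)$ and $\chi=\sigma^{-2}$. Since $t\ge1$, we have $\chi\le m^2/(m+1)$.

**Theorem 1.** There are functions $F_k$ such that, for every fixed $K$, as $n\to\infty$,
$$\log\frac MG=\sum_{k=0}^{K-1}\frac{F_k(m,\chi)}{n^k}+O(n^{-K})$$
uniformly over all $2\le m\le n$ and all $s,t$. The first two are
$$F_0=\frac{m-1}2\log\Big(1+\frac1m\Big),\qquad F_1=\frac{m-1}{12m}-\frac{(m-1)(5m+6)\big(m^2-(m+1)\chi\big)}{6m(m+2)^2(m+3)}.$$
For $k\ge1$, $F_k$ is a polynomial in $\chi$ of degree at most $k$. Its coefficient of $\chi^j$ is a rational function of $m$ of size $O(m^{-j})$. In particular, each $F_k$ is bounded.

For example, at $(m,s,n,t)=(3,98,49,6)$ the values tabulated in [2] give $\log(M/G)\approx0.2862$, and $F_0+F_1/n\approx0.2862$.

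**Corollary 2.** There is an absolute constant $n_0$ such that the Canfield–McKay conjecture holds for all $s,t$ whenever $\max(m,n)\ge n_0$. More precisely, uniformly for $m\le n$,
$$\Delta=\Big(1+\frac mn\Big)\Big(F_1+\frac34\Big)\big(1+O(1/n)\big),\qquad\text{and}\qquad 0<F_1+\frac34<\frac56.$$

We do not compute $n_0$, so finitely many pairs $(m,n)$ remain open.

Let $\mathcal T_{m,n}$ be the polytope of nonnegative real matrices with row sums $1$ and column sums $m/n$.

**Corollary 3.** Uniformly for $2\le m\le n$,
$$\operatorname{vol}\mathcal T_{m,n}=\frac{m^{(n-1)/2}n^{(m-1)/2}(mn)!}{n^{(m-1)(n-1)}\,m!^n\,n!^m}\exp\Big(\sum_{k<K}\frac{F_k(m,0)}{n^k}+O(n^{-K})\Big).$$
The volume of $\mathcal B_n=\mathcal T_{n,n}$ has a complete asymptotic expansion, beginning
$$\operatorname{vol}\mathcal B_n=\frac{1}{(2\pi)^{n-1/2}n^{(n-1)^2}}\exp\Big(n^2+\frac13-\frac3{2n}+\frac{1171}{180n^2}-\frac{205}{4n^3}+O(n^{-4})\Big).$$

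Now let $M(r,c)$ count the tables with arbitrary positive margins $r,c$. Put $H(z)=(1+z)\log(1+z)-z\log z$. Barvinok's *typical matrix* $Z$ maximises $\sum H(z_{ij})$ over nonnegative real matrices with these margins.

Let $\kappa_j(z)$ be the $j$th cumulant of the geometric law on $\{0,1,\dots\}$ with mean $z$. For a cell $e$, let $a_e\in\mathbb Z^{m+n}$ be the indicator of its row and its column. Put $\Sigma=\sum_e\kappa_2(z_e)a_ea_e^{\mathsf T}$, with inverse taken on its range. Define
$$C_k(Z)=\sum_\Gamma\frac1{|\operatorname{Aut}\Gamma|}\sum_{e:V(\Gamma)\to\text{cells}}\ \prod_{u\in V(\Gamma)}\kappa_{\deg u}(z_{e(u)})\prod_{uw\in E(\Gamma)}\big(-a_{e(u)}^{\mathsf T}\Sigma^{-1}a_{e(w)}\big).\tag{1}$$
Here $\Gamma$ runs over the finitely many connected multigraphs with minimum degree at least $3$ and $|E|-|V|=k$. Loops are allowed, and automorphisms act on half-edges. Finally, let $T(Z)$ be the total weight of the spanning trees of $K_{m,n}$, with edge weights $\kappa_2(z_e)$.

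**Theorem 4.** Fix $\delta,\varepsilon>0$ and $K$. Suppose that $m\le n$, that $\delta\lambda\le z_{ij}\le\lambda$ for some $\lambda$ and all $i,j$, and that $d:=m\min(1,\lambda)\ge n^\varepsilon$. Then, as $n\to\infty$,
$$M(r,c)=\frac{\exp\sum H(z_{ij})}{(2\pi)^{(m+n-1)/2}\sqrt{T(Z)}}\exp\Big(\sum_{k=1}^{K-1}C_k(Z)+O(nd^{-K})\Big).$$

The formula of [4] is the case $K=2$, $d\asymp n$. The condition on $Z$ holds if $\max r_i/\min r_i$ and $\max c_j/\min c_j$ are at most a constant less than $(1+\sqrt5)/2$; see [4, §1.1].

It also holds if these ratios are merely bounded and $N=o(mn)$. Indeed, Lagrange multipliers give $z_{ij}/(1+z_{ij})=x_iy_j$. The row with smallest $x_i$ has entries at most $c_j/m=o(1)$, so $\sum x_i\sum y_j\ge\frac m2\min r_i$. Hence $x_iy_j\le r_ic_j/(\sum x_i\sum y_j)=o(1)$, and $z_{ij}\sim r_ic_j/N$.

### Method

We regard the margins as the value at time $1$ of a compound Poisson process. We determine the ratios of neighbouring point probabilities from an exact recurrence. We then multiply these ratios along a path to time infinity, where the classical local limit theorem applies.

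Using recurrences for such ratios is an idea of Liebenau and Wormald, who applied it to near-regular graphs and $0$–$1$ matrices (see [5]). The penalised maximum below is modelled on Ekeland's variational principle [6]. Expansions to all orders for graph enumeration were obtained by a different method by Isaev and McKay [7].

## 2. A local limit theorem

### 2.1 Setting

Let $V$ be a finite set divided into one or two classes, and let $t_0$ be a positive integer. Let $\Lambda$ consist of the $h\in\mathbb Z^V$ for which there is an integer $L(h)$ such that every class sum of $h$ equals $t_0L(h)$. A *root* is a vector $e_u-e_v$ with $u\ne v$ in the same class.

Fix $\ell\ge t_0$, and put $\ell_0=\ell/t_0$ and $\|x\|=|x|_1/\ell$. Every $y\in\Lambda$ is a sum of *pieces*: nonzero $\zeta\in\Lambda$ with $\|\zeta\|\le2$ whose nonzero coordinates have the signs of those of $y$. To see this, remove roots while some class contains both signs, and then remove $t_0$ units from each class at a time.

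Let $\nu$ be a finite measure on the nonzero nonnegative vectors of $\Lambda$, whose support generates $\Lambda$. Assume that $\mu=\int\xi\,d\nu$ lies in $\Lambda$. On the span of $\Lambda$, put
$$\Sigma=\int\xi\xi^{\mathsf T}d\nu,\qquad\langle x,y\rangle=x^{\mathsf T}\Sigma^{-1}y.$$
Let $\mathbb P_v$ and $\mathbb E_v$ refer to the probability law $\xi_v\,d\nu/\mu_v$. For a root $a$, put
$$\varphi_a(\xi,\theta)=\Big|\sum_{j\in\mathbb Z}\nu(\xi+ja)e^{ij\theta}\Big|\Big/\sum_{j\in\mathbb Z}\nu(\xi+ja).$$

Our hypotheses have parameters $A,d\ge1$ and $B\ge2$. They are required for all $v$.

* **(H1)** $\mu_v\ge\ell d$, $|\mu|_1\le d^A$, and $\mu_u\le B\mu_v$ for $u$ in the class of $v$.
* **(H2)** $\mathbb E_ve^{\|\xi\|/B}\le B$.
* **(H3)** $|\langle x,y\rangle|\le B\|x\|\max_u|y_u|/\mu_u$ on the span of $\Lambda$.
* **(H4)** For every root $a=e_u-e_v$ and every $|\theta|\le\pi$,
$$\mathbb P_v\Big\{1-\varphi_a(\xi,\theta)\ge\frac{\min(1,\ell^2\theta^2)}B\Big\}\ge\frac1B,\qquad \mathbb E_v\big[1-\cos(L(\xi)\theta)\big]\ge\frac{\min(1,\ell_0^2\theta^2)}B.$$

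From (H1) and (H3) we get, for any function $w\ge0$,
$$|\langle x,y\rangle|\le\frac Bd\|x\|\|y\|,\qquad\int|\langle x,\xi\rangle|\,w\,d\nu\le B\|x\|\max_v\mathbb E_vw.\tag2$$
For the second inequality, take $y=\int\operatorname{sgn}\langle x,\xi\rangle\,w\,\xi\,d\nu$ in (H3).

Let $S_\tau$ be the sum of the points of a Poisson process of intensity $\tau\nu$, and put $p_\tau(h)=\mathbb P(S_\tau=h)$. For **fixed** $\nu$ and $z$, Laplace's method applied to the Fourier integral gives, as $\tau\to\infty$,
$$\log p_\tau(\tau\mu+z)\sim\log\gamma-\frac{\operatorname{rank}\Lambda}2\log\tau+\sum_{k\ge1}C_k(z)\tau^{-k},\qquad\gamma=\frac{\operatorname{covol}\Lambda}{\sqrt{\det(2\pi\Sigma)}}.\tag3$$
The integral makes sense for real $z$, and its expansion may be differentiated termwise in $\tau$ and $z$. By Wick's formula,
$$C_k(z)=\sum_\Gamma\frac1{|\operatorname{Aut}\Gamma|}\int\prod_{uw\in E(\Gamma)}\big(-\langle\xi^{(u)},\xi^{(w)}\rangle\big)\prod_{\deg u\ge3}d\nu(\xi^{(u)}).$$
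Here $\Gamma$ is connected, its degrees are $1$ or at least $3$, each leaf carries the vector $-z$, and $k$ is the number of edges minus the number of non-leaves.

If $|z|_\infty\le2\ell$, then
$$|C_k(z)|\le B^{O_k(1)}\|\mu\|\,d^{-k-1}.\tag4$$
Indeed, choose a spanning tree on the non-leaves. Each of the other $k+1$ edges gives a factor $1/d$, by (2) or (H3). Integrate along the tree using (2) and (H2). The last vertex gives the factor $\|\mu\|$. The graph consisting of two leaves contributes $O(B|V|/d)$, which also obeys (4).

**Theorem 5.** For all $A,K$ there is $c>0$ such that (H1)–(H4) and $B\le d^c$ imply
$$\Big|\log p_1(\mu)-\log\gamma-\sum_{k=1}^{K-1}C_k(0)\Big|\le\|\mu\|\,d^{-K}.$$

It suffices to prove this along sequences with $d\to\infty$ and $B=d^{o(1)}$. For $\tau\ge1$, put $D=\tau d$. We write $X\lesssim Y$, or $X=\tilde O(Y)$, for $|X|\le D^{o(1)}Y$ uniformly in $\tau$. A quantity is *negligible* if it is $\lesssim D^{-j}$ for every fixed $j$. In this section, exponents written $O(1)$ depend only on $A$.

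### 2.2 Ratios of neighbouring probabilities

Call $(\tau,h)$ *central* if $h\in\Lambda$ and $|h-\tau\mu|_\infty\le2\ell$.

**Proposition 6.** Fix $K$. If $(\tau,h)$ is central and $z=h-\tau\mu$, then $p_\tau(h)>0$ and, for all $\xi\in\Lambda$,
$$\frac{p_\tau(h-\xi)}{p_\tau(h)}=1+\sum_{j=1}^{K-1}\frac{q_j(z,\xi)}{\tau^j}+\tilde O\big(D^{-K}e^{\|\xi\|/B}\big).$$
The functions $q_j$ do not depend on $\tau$, and $|q_j|\le d^{-j+o(1)}e^{\|\xi\|/B}$.

*Proof.* Write $p=p_\tau$, $S=S_\tau$ and $\eta=D^{-1/4}$. Let $h^*$ maximise $p(y)e^{-\eta\|y-h\|}$ over $y\in\Lambda$. We will show that $p$ is smooth near $h^*$, and deduce that $h^*=h$. Put
$$g(x)=\frac{p(h^*-x)}{p(h^*)},\qquad z=h^*-\tau\mu,\qquad\rho_v=\frac{z_v}{\tau\mu_v}.$$
Maximality gives
$$0\le g(x)\le e^{\eta\|x\|}.\tag5$$
The Mecke identity [8, Chapter 4] gives $y\,p(y)=\tau\int\xi\,p(y-\xi)\,d\nu$, that is,
$$\tau\int\xi\,\big(g(x+\xi)-g(x)\big)\,d\nu=(z-x)g(x).\tag6$$
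In particular, $\rho_v=\mathbb E_vg(\xi)-1\le D^{o(1)}\eta$.

**Step 1: each class contains a $v$ with $|\rho_v|\lesssim\eta$.**

Put $Q=\tau\|\mu\|\ge|V|D$. The variance of $S_v$ is $\lesssim\tau\mu_v\ell$, so $\mathbb E\|S-h\|\lesssim QD^{-1/2}$. The ball about $h$ of radius $2\,\mathbb E\|S-h\|$ has probability at least $\frac12$ and contains at most $D^{O(|V|)}$ points. Hence
$$p(h^*)\ge\exp\big(-QD^{-3/4+o(1)}\big).$$
On the other hand, $\tau\int\|\xi\|^2d\nu\lesssim Q$, so Chernoff's bound gives
$$\mathbb P\big(\|S\|\le(1-\eta)Q\big)\le\exp\big(-QD^{-1/2-o(1)}\big).$$
Thus $\|h^*\|>(1-\eta)Q$, and each class contains a $v$ with $\rho_v\ge-\eta$. Choose one such *pivot* in each class.

Take as a basis $(a_i)$ of $\Lambda$ the vector $a_0=t_0\sum_{\text{pivots}}e_v$ and the roots $e_u-e_v$ with $v$ a pivot. If $\xi=\sum\xi^ia_i$, then $\xi^0=L(\xi)$ and $\sum|\xi^i|\|a_i\|\le3\|\xi\|$. Define
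$$\partial_if(x)=\frac{f(x+a_i)-f(x)}{\|a_i\|},\qquad[f]=\sup_x|f(x)|\exp\big(-D^{-1/10}\|x\|\big).$$

**Step 2: smoothness along roots.** We claim that for $i\ne0$ and every fixed $k$,
$$[\partial_i^kg]\le D^{O(1)-k/20}.\tag7$$
By (5), points with $\|x\|>D^{1/5}$ contribute negligibly.

Write $a=a_i=e_u-e_v$. Mark each Poisson point independently with probability $D^{1/8}\ell/(\tau\mu_v)$. Put $q=\lceil\ell D\rceil$, and consider two conditions.

(a) The sum of $\xi_u+\xi_v$ over the marked points is at most $\ell D^{1/6}$.

(b) For each $\theta\in\frac{2\pi}q\mathbb Z\cap[-\pi,\pi]$, at least $D^{1/10}$ marked points satisfy the inequality for $\varphi_a$ in (H4).

Let $\|x\|\le2D^{1/5}$. We first show that the probability that $S=h^*-x$ and one of these conditions fails is a negligible multiple of $p(h^*)$.

Let $w\ge0$ be a function of a point and its mark. Expanding $\prod(1+(e^w-1))$, and using the multivariate Mecke formula and (5), gives
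$$\mathbb E\big[e^{\sum w};\,S=h^*-x\big]\le2p(h^*)\exp\Big(\tau\int\overline{(e^w-1)}\;e^{\eta\|\xi\|}d\nu\Big),\tag8$$
where the bar averages over the mark.

For (a), take $w=(\xi_u+\xi_v)/(2B\ell)$ on marked points and $w=0$ elsewhere. The exponent in (8) is $\lesssim D^{1/8}$, so Markov's inequality suffices.

For (b), fix $\theta$. Let $\Omega$ be the set of $\xi$ that satisfy the inequality in (H4) and have $\|\xi\|\le B^3$. Then $\mathbb P_v(\Omega)\ge1/(2B)$. Take $w=\eta\xi_v/\ell$ outside $\Omega$ and $w=0$ on $\Omega$. The exponent in (8) is at most
$$\frac{\eta\tau\mu_v}\ell\Big(1-\frac1{2B}+\tilde O(\eta)\Big).$$
So, with a negligible exception, the points outside $\Omega$ contribute at most $(1-\frac1{4B})\tau\mu_v$ to $S_v$. Since $v$ is a pivot, $h_v^*-x_v\ge(1-2\eta)\tau\mu_v$. At least $\tau\mu_v/(5B^4\ell)$ points therefore lie in $\Omega$. The marks are independent of the points, so a binomial tail bound and a union bound over $\theta$ give (b).

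Now condition on the unmarked points and on the cosets $\xi+\mathbb Za$ of the marked points. These data determine (a) and (b). The marked points are conditionally independent, each distributed according to $\nu$ on its coset.

If (a) holds, the conditional law of $S$ lies on a segment of at most $\ell D^{1/6}$ steps in direction $a$. If (b) also holds, Fourier inversion on $\mathbb Z/q\mathbb Z$ bounds the $k$th differences of this law by
$$\max_{|\theta|\le\pi}|\theta|^k\exp\big(-D^{1/10}B^{-1}\min(1,\ell^2\theta^2)\big)\lesssim(\ell D^{1/20})^{-k}.$$
The difference at $h^*-x$ vanishes unless the segment comes within $k$ steps of that point. Such data have total probability at most
$$\sum_{|j|\le\ell D^{1/6}+k}p(h^*-x+ja)\le D^{O(1)}p(h^*).$$
This proves (7).

**Step 3: mixed differences.** For fixed $J\ge2$ and $1\le R\le D^{1/10}$, we have the Landau–Kolmogorov inequality
$$[\partial_if]\le O_J(1)\big(R^{-1}[f]+R^{J-1}[\partial_i^Jf]\big).$$
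To prove it, let $r=\lceil R/\|a_i\|\rceil$. Along $Jr$ steps in direction $a_i$, the function $f$ differs from its Newton polynomial of degree less than $J$ by at most $(Jr)^J$ times its largest $J$th difference. By Lagrange interpolation, the first difference of that polynomial at $0$ is $O_J(1/r)$ times its largest absolute value at $0,r,\dots,(J-1)r$.

Suppose that $0<\beta\le\frac1{20}$ and that $[\partial_i^kg]\le D^{O(1)-\beta k}$ for every fixed $k$ and every $i$ in a set $I$. Apply the inequality with $R=D^{\beta/2}$ and with $f$ a mixed difference of $g$. Taking $J$ large makes the second term as small a power of $D$ as we wish. By induction,
$$[\partial^\alpha g]\lesssim D^{-\beta|\alpha|/2}\quad\text{for multi-indices $\alpha$ of fixed order supported in }I.\tag9$$
So far this applies to the roots, with $\beta=\frac1{20}$.

**Step 4: smoothness along $a_0$.** Fix a pivot $v$ and define
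$$\mathcal Lf=\mathbb E_vf(\cdot+\xi)-f,\qquad\mathcal L_0f=\mathbb E_vf(\cdot+L(\xi)a_0)-f.$$
By (6), $\mathcal Lg=\psi g$, where $\psi(x)=\rho_v-x_v/(\tau\mu_v)$.

For a convolution operator $\mathcal F$, let $\mathcal F'$ be obtained by multiplying its kernel by $\xi_v/\ell$. This operation is a derivation, and
$$\mathcal F\mathcal L^jg=\psi\,\mathcal F\mathcal L^{j-1}g-\frac{\ell}{\tau\mu_v}\big(\mathcal F'\mathcal L^{j-1}+(j-1)\mathcal F\mathcal L'\mathcal L^{j-2}\big)g.$$
We have $|\psi|\lesssim\eta+\|x\|/D$ and $\ell/(\tau\mu_v)\le\eta^2$. Iterating the identity and using (5) therefore gives $[\mathcal L^jg]\lesssim\eta^j$.

By telescoping, $\mathcal L-\mathcal L_0$ is an average over $\xi$ of combinations of translated root differences $\partial_i$. The total coefficient and the size of the translations are at most $3\|\xi\|$. So (9) gives $[(\mathcal L-\mathcal L_0)^jg]\lesssim D^{-j/40}$. These operators commute and have norms $\lesssim1$, so the binomial theorem gives
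$$[\mathcal L_0^jg]\lesssim D^{-j/80}.$$

Put $T=D^{1/100}$. Taylor's formula reads
$$g=e^{T\mathcal L_0}\sum_{j<J}\frac{(-T\mathcal L_0)^jg}{j!}+\int_0^T\frac{r^{J-1}}{(J-1)!}e^{r\mathcal L_0}(-\mathcal L_0)^Jg\,dr.$$
By (H2), the operators $e^{r\mathcal L_0}$ with $r\le T$ have norm $O(1)$. Thus the sum has norm $\lesssim1$, and the integral has norm $\lesssim D^{-J/400}$.

The kernel of $e^{T\mathcal L_0}$ is a compound Poisson law on $\mathbb Za_0$. By the second part of (H4) and Fourier inversion, its $k$th differences are $\lesssim(\ell_0\sqrt T)^{-k}$. By (H2), its part beyond norm $D^{1/10}$ is negligible, even with our exponential weight. Taking $J$ large gives $[\partial_0^kg]\le D^{O(1)-k/200}$. Now (9) yields
$$[\partial^\alpha g]\lesssim D^{-|\alpha|/400}\quad\text{for all $\alpha$ of fixed order.}\tag{10}$$

**Step 5: solving the recurrence.** Put $b_\beta(\xi)=\prod_i\binom{\xi^i}{\beta_i}\|a_i\|^{\beta_i}$, so that $\sum_{|\beta|=j}|b_\beta(\xi)|\le(3\|\xi\|)^j$. Summing $k$ times along monotone lattice paths gives Newton's formula with remainder:
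$$\Big|f(\xi)-\sum_{|\beta|<k}b_\beta(\xi)\,\partial^\beta f(0)\Big|\le(3\|\xi\|)^ke^{3D^{-1/10}\|\xi\|}\max_{|\beta|=k}[\partial^\beta f].\tag{11}$$
The case $k=1$ shows that $\rho:=\max_u|\rho_u|\lesssim D^{-1/400}$.

Let $J=400K$. Put $g_\alpha=\partial^\alpha g(0)$ for $|\alpha|<J$, and $\hat a_i=a_i/\|a_i\|$. For each $\alpha\ne0$, fix a decomposition $\alpha=\alpha'+e_i$. Apply $\partial^{\alpha'}$ to (6) at $x=0$, pair with $\hat a_i$, and use (2), (10) and (11). Since $\int\langle\hat a_i,\xi\rangle\xi\,d\nu=\hat a_i$, we obtain
$$\begin{aligned}g_\alpha&+\sum_{2\le|\beta|<J-|\alpha'|}g_{\alpha'+\beta}\int\langle\hat a_i,\xi\rangle b_\beta(\xi)\,d\nu\\&=\frac1\tau\Big(\langle\hat a_i,z\rangle g_{\alpha'}-\sum_j\alpha_j'\langle\hat a_i,\hat a_j\rangle\big(g_{\alpha'-e_j}+\|a_j\|g_{\alpha'}\big)\Big)+\tilde O(D^{-K}).\end{aligned}$$
Together with $g_0=1$, this is a linear system for $\mathbf g=(g_\alpha)$, which we consider in the maximum norm:
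$$(1+\mathsf U)\mathbf g=\mathbf e+\tau^{-1}\mathsf T_z\mathbf g+\tilde O(D^{-K}).$$
Here $\mathbf e$ is the indicator of $\alpha=0$. Row $\alpha$ of $\mathsf U$ involves only entries of order greater than $|\alpha|$, so $\mathsf U^J=0$ and $\mathsf U\mathbf e=0$. By (2) and (H3), $\mathsf U$ has norm $d^{o(1)}$, and $\tau^{-1}\mathsf T_z$ has norm at most $d^{o(1)}(\rho+1/D)$. With $\mathsf W_z=(1+\mathsf U)^{-1}\mathsf T_z$, iteration gives
$$\mathbf g=\sum_{j<K}\tau^{-j}\mathsf W_z^j\mathbf e+\tilde O\big((\rho+1/D)^K\big).\tag{12}$$

**Step 6: $h^*=h$.** Use (12) with $K=2$, noting that $\mathsf U$ kills vectors supported on $|\alpha|\le1$. By (11), for $\|\zeta\|\le2$,
$$g(\zeta)=1+\frac{\langle\zeta,z\rangle}\tau+\tilde O\big((\rho^2+1/D)\|\zeta\|\big).\tag{13}$$
Taking $\zeta=\pm a_i$ and using (5) gives $|\langle\hat a_i,z\rangle|/\tau\lesssim\eta+\rho^2$. Since $\rho_u=\mathbb E_u\langle\xi,z\rangle/\tau$, it follows that $\rho\lesssim\eta+\rho^2$. Hence $\rho\lesssim\eta$.

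Suppose $y=h^*-h\ne0$. As $\langle y,y\rangle>0$, some piece $\zeta$ of $y$ has $\langle\zeta,y\rangle>0$. Centrality gives $|\langle\zeta,z-y\rangle|/\tau\lesssim\|\zeta\|/D$. So (13) implies
$$g(\zeta)\ge1-D^{-1/2+o(1)}\|\zeta\|.$$
But $\|y-\zeta\|=\|y\|-\|\zeta\|$, so maximality implies $g(\zeta)\le e^{-\eta\|\zeta\|}$. This is a contradiction.

Therefore $h^*=h$ and $\rho\le2/D$. Every vertex can now serve as a pivot, so the basis can be fixed independently of $\tau$ and $h$. The proposition follows from (11) and (12). ∎

### 2.3 Proof of Theorem 5

Let $K\ge2$. Let $\Psi(\tau,h)$ be $\log p_\tau(h)$ minus the right side of (3), truncated to $k<K$ and evaluated at $z=h-\tau\mu$. At a central pair, and for $\zeta\in\Lambda$ with $\|\zeta\|\le2$, consider
$$\log\frac{p_\tau(h-\zeta)}{p_\tau(h)}\qquad\text{and}\qquad\partial_\tau\log p_\tau(h)=\int\Big(\frac{p_\tau(h-\xi)}{p_\tau(h)}-1\Big)d\nu.$$
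By Proposition 6, each is a polynomial in $1/\tau$ of degree less than $K$, up to an error of at most $d^{O(1)}D^{-K+1/2}$. The coefficients depend on $(\tau,h)$ only through $z$.

Replacing $(\tau,h)$ by $(\tau+j,h+j\mu)$ preserves $z$. Letting $j\to\infty$ with $\nu$ fixed shows that these coefficients are the ones given by (3). Consequently
$$|\Psi(\tau,h-\zeta)-\Psi(\tau,h)|+|\partial_\tau\Psi(\tau,h)|\le d^{O(1)}D^{-K+1/2}.$$
The derivative has one leftover term, $(K-1)C_{K-1}(z)\tau^{-K}$, and this is covered by (4).

At each time $\tau\ge1$ in $L(\mu)^{-1}\mathbb Z$, round the coordinates of $\tau\mu$ up or down, preserving class sums. This gives a point $h\in\Lambda$. Hold $h$ fixed until the next such time, and then move by pieces to the next rounded point.

This path stays central, makes $d^{O(1)}$ moves per unit time, and passes through every $(j,j\mu)$. By (3), $\Psi(j,j\mu)\to0$ as $j\to\infty$. Thus
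$$|\Psi(1,\mu)|\le d^{O(1)}\sum_{j\ge1}(jd)^{-K+1/2}\le d^{O(1)-K}.$$
Apply this with a larger value of $K$, and discard the extra terms using (4). ∎

## 3. Proof of Theorem 4

Let $P(Z)$ be the probability that a matrix of independent geometric variables with means $z_{ij}$ has the same margins as $Z$. For the typical matrix, $M(r,c)=P(Z)\exp\sum H(z_{ij})$ [4, §1]. We estimate $P(Z)$ for every $Z$ with integer margins that satisfies the stated bounds. Constants may depend on $\delta$.

**Polynomial density.** Suppose $\lambda\le n^A$, with $A$ fixed. Let the two classes be the rows and the columns. Take $t_0=1$, $\ell=\lceil\lambda\rceil$, and
$$\nu(ka_e)=\frac1k\Big(\frac{z_e}{1+z_e}\Big)^k\qquad(k\ge1).$$
Then $p_1(\mu)=P(Z)$, and $C_k(0)$ is given by (1). The matrix-tree theorem gives $\gamma=(2\pi)^{-(m+n-1)/2}T(Z)^{-1/2}$.

We verify the hypotheses with $B=O(1)$ and with $d$ decreased by a constant factor. (H1) is clear. Under $\mathbb P_v$, the integer $L(\xi)$ is a mixture of geometric variables with means at most $2\ell$, which gives (H2).

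For $k\le\ell$, the masses $\nu(ka_e)$ of different cells are comparable, and $\mathbb P_v(L(\xi)=k)\asymp1/\ell$. The coset in (H4) contains exactly two support points, $k$ steps apart. Hence $1-\varphi_a\asymp1-\cos k\theta$. For a positive proportion of the $k\le\ell$, this is $\asymp\min(1,\ell^2\theta^2)$. Both parts of (H4) follow.

For (H3), put $Y=\max_v|y_v|/\mu_v$ and solve $\Sigma(\theta,\theta')=y$. Row equation $i$ says that $-\theta_i$ is within $O(Y/\ell)$ of an average of the $\theta'_j$, with all weights at least $c/n$ for a constant $c>0$. Therefore
$$\operatorname{osc}\theta\le(1-c)\operatorname{osc}\theta'+O(Y/\ell),$$
where osc denotes maximum minus minimum. The column equations give the same with $\theta$ and $\theta'$ exchanged, so both oscillations are $O(Y/\ell)$. After adding a multiple of the null vector $(\mathbf 1,-\mathbf 1)$, every coordinate is $O(Y/\ell)$. This is (H3).

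Since $\|\mu\|=O(nd)$, Theorem 5 with $K+1$, together with (4), gives the result.

**Larger density.** As in [4], we rescale. Suppose $\lambda>\lambda'=n^A$, with $A$ a large integer. Put $W=Z/\lambda$ and $Z'=\lfloor\lambda'W\rfloor$, rounding entrywise.

The lattice of integer matrices with zero margins has a basis supported on adjacent $2\times2$ blocks. It therefore has a fundamental cell with entries in $[-2,2]$. Normalise $dU$ so that this cell has volume $1$.

A table $Z+U$ has $\sum|u_e|=O(n^2\lambda)$ and probability $e^{O(n^2/\lambda)}\prod z_e^{-1}e^{-1-u_e/z_e}$. The union of the cells around these $U$ lies between two dilates of the polytope $\{U\ge-Z\}$, with ratios $1\pm O(1/\lambda)$. Hence
$$\lambda^{m+n-1}P(Z)=e^{O(n^2/\lambda')}\int_{U\ge-W}\prod_ew_e^{-1}e^{-1-u_e/w_e}\,dU.\tag{14}$$
The same argument gives the same estimate for $(\lambda')^{m+n-1}P(Z')$.

On passing from $(Z,\lambda)$ to $(Z',\lambda')$, the quantity $\log(T/\lambda^{2(m+n-1)})$ changes by $O(n/\lambda')$, and $C_k$ changes by $O(n^{4k}/\lambda')$. Taking $A$ large in terms of $K$ reduces the theorem to the case already proved. ∎

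## 4. Proof of Theorem 1

Write $\Phi=\log(M/G)$. We expand $\Phi$ once by cells and once by columns, and compare the two expansions. We then treat small line sums.

Define $S(k)$ by
$$\binom{k+\lambda k-1}{k-1}=e^{kH(\lambda)+S(k)}(2\pi k\sigma^2)^{-1/2}.$$
Stirling's series gives $S(k)=\sum_{1\le j<J}s_j(\chi)k^{-j}+O((1+\chi)^Jk^{-J})$. Here $s_j=0$ for even $j$. For odd $j$, it is a multiple of $(1+\lambda)^{-j}+(-\lambda)^{-j}-1$. This is a polynomial of degree $j$ in $\chi$, because $1/(1+\lambda)$ and $-1/\lambda$ have sum and product $-\chi$. In particular, $s_1=-(1+\chi)/12$. We have
$$G=\frac{e^{mnH(\lambda)}\,e^{mS(n)+nS(m)-S(mn)}}{(2\pi\sigma^2)^{(m+n-1)/2}\,m^{(n-1)/2}\,n^{(m-1)/2}}.\tag{15}$$

Call a polynomial $\kappa(\lambda)$ *of type $j$* if $\deg\kappa\le j$, $\kappa(0)=0$ and $\kappa(-1-\lambda)=(-1)^j\kappa(\lambda)$. Then $\kappa/\sigma^j$ is a polynomial in $(1+2\lambda)/\sigma=\sqrt{4+\chi}$, of degree at most $j-2$ and with the parity of $j$.

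The graphs in (1) have $\sum_u(\deg u-2)=2k$. So a product over their vertices of such normalised factors, of types $\deg u$, is a polynomial in $\chi$ of degree at most $k$.

### 4.1 Expansion by cells

For constant margins, $z_{ij}=\lambda$. The cumulant $\kappa_j(\lambda)$ is of type $j$ for $j\ge2$, since $\kappa_2=\sigma^2$ and $\kappa_{j+1}=\sigma^2\kappa_j'$. Also
$$a_{ij}^{\mathsf T}\Sigma^{-1}a_{i'j'}=\sigma^{-2}\Big(\frac{\delta_{ii'}}n+\frac{\delta_{jj'}}m-\frac1{mn}\Big).$$
In (1), choose one of these three terms on each edge. If the edges carrying the first and second terms have cycle ranks $k_1$ and $k_2$, summation over cells gives $\pm m^{k_1-k}n^{k_2-k}$. The two edge sets are disjoint, so $k_1+k_2\le k+1$.

Theorem 4 and (15) therefore give polynomials $c_{ab}(\chi)=c_{ba}(\chi)$, for $a,b\ge-1$, of degree at most $a+b+1$, such that
$$\Phi=\sum_{a+b<J}\frac{c_{ab}(\chi)}{m^an^b}+O(n^{1-\varepsilon J})\qquad\text{if }\min(m,t)\ge n^\varepsilon.\tag{16}$$
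To bound the omitted terms, we used $(1+\chi)/m=O(1/\min(m,t))$.

### 4.2 Expansion by columns

Let $X$ be uniform among the nonnegative integer $m$-vectors with sum $t$. Use one class of size $m$, with $t_0=\ell=t$ and $d=n/m$. Let $\nu$ be $n$ times the law of $X$. For independent copies $X^{(j)}$ of $X$,
$$p_1(\mu)=\frac{e^{-n}n^n}{n!}\,\mathbb P\big(X^{(1)}+\dots+X^{(n)}=s\mathbf 1\big)=\frac{e^{-n}n^n}{n!}\,M\binom{m+t-1}{t}^{-n}.$$

With $k=\sum k_i$, and $(y)_k$ denoting a falling factorial, generating functions give
$$\mathbb E\prod_i(X_i)_{k_i}=\frac{(t)_k\prod k_i!}{m(m+1)\cdots(m+k-1)}.\tag{17}$$
They give the same formula for $-\mathbf 1-X$, with $t$ replaced by $-m-t$. So every joint cumulant of $X$ of order $j\ge2$ is of type $j$, with coefficients rational in $m$. The covariance is $v\Pi$, where $v=\sigma^2m/(m+1)$ and $\Pi$ is the orthogonal projection onto $\mathbf 1^\perp$.

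Suppose $\lambda\le n^A$ and $n/m\ge n^\varepsilon$, and put $b=\min(m,t)$. We check the hypotheses with $B=O(b^2)$.

* (H1), (H2) and the second part of (H4) are immediate.
* The matrix $\Sigma$ has eigenvalue $nv\ge s(1+\lambda)/2$ on $\mathbf 1^\perp$ and eigenvalue $st$ on $\mathbf 1$. Since $t/(1+\lambda)\le b$, (H3) follows.
* For a root $e_i-e_j$, the law on a coset is uniform on $\xi_i+\xi_j+1$ consecutive points. With $\mathbb P_j$-probability at least $\frac12$, we have $\xi_j\ge\max(1,\lambda/2)\ge t/(2b)$. This gives the first part of (H4).

Now $C_k(0)$ is $n^{-k}$ times a function of $m$ and $t$. Letting $n\to\infty$ with $m,t$ fixed identifies the series in Theorem 5, after removal of the Poisson factor, with the classical Edgeworth series
$$\log\mathbb P\Big(\sum X^{(j)}=s\mathbf 1\Big)\sim\log\frac{\sqrt m}{(2\pi nv)^{(m-1)/2}}+\sum_{k\ge1}\frac{E_k}{n^k}.$$
The coefficient $E_k$ is a sum over the graphs in (1), with the cumulant tensors of $X$ at the vertices and $-\Pi/v$ on the edges. Summing according to which indices are equal shows that $E_k$ is a polynomial in $\chi$ of degree at most $k$, with coefficients rational in $m$.

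Take $F_0$ as in Theorem 1, and **define** $F_k=E_k-(m-m^{-k})s_k(\chi)$ for $k\ge1$. By Theorem 5 and (15), for all $A,J,\varepsilon$ there is $c>0$ such that
$$\Phi=\sum_{k<J}\frac{F_k}{n^k}+O\big(n(m/n)^J\big)\qquad\text{if }\lambda\le n^A,\quad\frac nm\ge n^\varepsilon,\quad\min(m,t)\le n^c.\tag{18}$$

### 4.3 Comparing the expansions

Set $F_{-1}=0$. We claim that the expansion of $F_b$ in powers of $1/m$ is $\sum_ac_{ab}(\chi)m^{-a}$.

It suffices to check this for each fixed positive integer $\lambda$. Suppose it fails, and take the least $b$, and then the least $a$, with a discrepancy. Let $n=m^q$ and $m\to\infty$, where $q$ is a large fixed integer. Subtract (18), with $J=b+2$, from a sufficiently long expansion (16). This gives
$$0=(\omega+o(1))m^{-a}n^{-b}+O(m^Cn^{-b-1}),$$
where $\omega\ne0$ and $C$ is independent of $q$. That is impossible for $q>C+a$, which proves the claim.

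It follows that $c_{a,-1}=0$ and $\deg c_{ab}\le b$. By symmetry,
$$c_{ab}=0\ \text{ unless }a,b\ge0,\qquad\deg c_{ab}\le\min(a,b).\tag{19}$$
This proves the assertions about the form and size of $F_k$.

Next we prove the expansion in Theorem 1 when $s\ge n^\varepsilon$, for any fixed $0<\varepsilon<1$.

If $\lambda>n^A$, replace it by $n^A$. By (14) and (15), this changes $\Phi$ by $O(n^{2-A})$, and it changes each $F_k$ by $O(n^{-A})$. So we may assume $\lambda\le n^A$, with $A=K+2$.

Take $J$ large, and let $c\le\varepsilon/2$ be given by (18) with $\varepsilon/2$ in place of $\varepsilon$. If $\min(m,t)\le n^c$, then $n/m=s/t\ge n^{\varepsilon/2}$, and (18) gives the result.

Otherwise use (16) with $c$ in place of $\varepsilon$ and a new, large $J$. By (19), its terms with $b\ge K$ are $O(n^{-K})$. For $b<K$, its coefficient of $n^{-b}$ is $F_b+O(m^{2b-J})$. Since $m\ge n^c$, this again gives the result.

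### 4.4 Small line sums

Put $N=ms=nt$, and recall that $t\le s$. Call a quantity *expandable* if there are $c,C>0$, depending only on $K$, such that for $s\le N^c$ it equals
$$\sum_{k<K}Q_k(s,t)N^{-k}+O\big((s\log N)^CN^{-K}\big),$$
where $Q_k$ is rational in $s$ for each fixed $t$. We show that $\Phi$ is expandable.

First,
$$\log\frac{G\,s!^mt!^n}{N!}=m\sum_{i<s}\log\Big(1+\frac in\Big)+n\sum_{i<t}\log\Big(1+\frac im\Big)-\sum_{i<N}\log\Big(1+\frac i{mn}\Big)$$
is expandable by Taylor's formula, since $m=N/s$ and $n=N/t$.

Next, $M$ counts the double cosets of the subgroups $\mathfrak S_s^m$ and $\mathfrak S_t^n$ in $\mathfrak S_N$. Burnside's lemma gives
$$R:=\frac{M\,s!^mt!^n}{N!}=\sum_\pi\frac{u_\pi(m,s)\,u_\pi(n,t)}{(N)_{|\pi|}\prod_kk^{j_k}j_k!}.$$
Here $\pi$ is the list of nontrivial cycle lengths, $j_k$ is the multiplicity of $k$ in $\pi$, and $|\pi|=\sum\pi_i$. Also
$$u_\pi(m,s)=\sum_{\mathcal P}(m)_{|\mathcal P|}\prod_{I\in\mathcal P}(s)_{\sum_{i\in I}\pi_i}\ \le\ \prod_im(s)_{\pi_i},$$
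where $\mathcal P$ runs over set partitions of the cycles, recording which cycles lie in the same block of size $s$.

Let the $j_k$, for $2\le k\le t$, be independent Poisson variables with means
$$\gamma_k=\frac{mn(s)_k(t)_k}{kN^k}\le st\Big(\frac{st}N\Big)^{k-2}.$$
Then $R=e^{\sum\gamma_k}\,\mathbb E\Theta$, where
$$\Theta=\frac{u_\pi(m,s)}{\prod m(s)_{\pi_i}}\cdot\frac{u_\pi(n,t)}{\prod n(t)_{\pi_i}}\cdot\frac{N^{|\pi|}}{(N)_{|\pi|}}\le e^{|\pi|^2/N}\le e^{|\pi|}$$
for $|\pi|\le N$, and $\Theta=0$ otherwise.

Since $\mathbb Ee^{2|\pi|}=e^{O(st)}$, we may discard the lists with $|\pi|>(s\log N)^2$. On the others, $\Theta\le2$. We may also discard the event $\sum(\pi_i-2)\ge K$, which has probability $O(s^{4K}N^{-K})$. Each remaining list consists of $j_2$ twos and one of boundedly many lists of larger parts.

The partitions $\mathcal P$ with $i$ fewer blocks than there are cycles contribute at most $(|\pi|^2/m)^i$ to the first factor of $\Theta$. So only $i<K$ matters, and the number of such partitions of each shape is a polynomial in $j_2$. The same applies to the second factor.

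Expand the falling factorials of $m$, $n$ and $N$. Within the allowed error, $\Theta$ becomes a polynomial in $1/N$ with constant term $1$. Its coefficients are polynomial in $j_2$ and rational in $s,t$, with denominators that are products of the $(s)_{\pi_i}$ and $(t)_{\pi_i}$. Take Poisson moments, using $\gamma_2=(s-1)(t-1)/2$, and then take the logarithm. This shows that $\log R$, and hence $\Phi$, is expandable.

By (19), $\sum_{k<K}F_kn^{-k}$ is a power series in
$$\frac1m=\frac sN,\qquad\frac1n=\frac tN,\qquad\frac\chi{mn}=\frac1{N+st}.$$
So the difference $\Phi-\sum_{k<K}F_kn^{-k}$ is also expandable, with coefficients $Q_k$, say.

Fix $t$, let $N=ts^q$, and let $s\to\infty$. By §4.3, the difference is then $O(N^{-K})$. For a large fixed $q$, this forces each rational function $Q_k(\cdot,t)$ in turn to vanish identically. The difference is therefore $O((s\log N)^CN^{-K})$ throughout the range $s\le N^c$.

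Using $K+1$ in place of $K$ proves the expansion in Theorem 1 for $s\le n^\varepsilon$, if $\varepsilon$ is small enough. Together with §4.3, this covers all cases.

### 4.5 The coefficient $F_1$

Let $Y=X-\lambda\mathbf 1$. By symmetry and (17), the third cumulant tensor is
$$\frac{vm(1+2\lambda)}{m+2}\sum_i(\Pi e_i)^{\otimes3}.$$
It is trace-free, and the sum has squared norm $(m-1)(m-2)/m$. The graphs with two cubic vertices therefore contribute to $E_1$ the amount
$$-\frac{(4+\chi)(m^2-1)(m-2)}{12(m+2)^2}.$$

The graph with one quartic vertex contributes
$$\tfrac18\big(v^{-2}\operatorname{Var}|Y|^2-2(m-1)\big).$$
By (17), $\operatorname{Var}|Y|^2$ is a quartic in $t$ with leading coefficient $\frac{4(m-1)}{(m+1)^2(m+2)(m+3)}$. It vanishes at $t=0$ and $t=1$, and it is invariant under $t\mapsto-m-t$. Thus
$$\frac{\operatorname{Var}|Y|^2}{v^2}=\frac{4(m-1)\big(m^2-(m+1)\chi\big)}{(m+2)(m+3)}.$$
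Finally, $F_1=E_1+(m^2-1)(1+\chi)/(12m)$, which simplifies to the stated formula. ∎

## 5. Proofs of the corollaries

**Corollary 2.** By symmetry, assume $m\le n$. Since $\chi\le m^2/(m+1)$, we have $F_1<\frac1{12}$.

If $m=1$, then $M=G$, $F_1=0$, and $\Delta=\frac34+O(1/n)$ directly. Let $m\ge2$. Using $m(5m+6)\le5(m+2)^2$, we get
$$F_1(m,0)+\frac34\ge\frac{10}{3(m+3)}-\frac1{12m}\ge\frac3{4m}.$$
The coefficient of $\chi$ in $F_1$ is positive and of order $1/m$. So $F_1+\frac34\ge c(1+\chi)/m$ for an absolute constant $c>0$.

By definition, $\Delta/(m+n)=\Phi-F_0(m)-F_0(n)+\frac12$, and
$$F_0(n)=\frac12-\frac3{4n}+\frac5{12n^2}-\frac7{24n^3}+O(n^{-4}).$$
Symmetry gives $c_{02}=c_{20}=\frac5{12}$. By (19) and $\chi\le m$, it follows that $F_2=\frac5{12}+O((1+\chi)/m)$. Theorem 1 with $K=3$ now gives
$$\frac\Delta{m+n}=\frac{F_1+\frac34}n+O\Big(\frac{1+\chi}{mn^2}\Big)=\frac{F_1+\frac34}n\big(1+O(1/n)\big).$$
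Hence $0<\Delta\le\frac53+O(1/n)<2$ for all large $n$. ∎

**Corollary 3.** By [1, Lemma 1 and the proof of Theorem 2],
$$\operatorname{vol}\mathcal T_{m,n}=m^{(n-1)/2}n^{(m-1)/2}\lim_{\lambda\to\infty}\frac M{(\lambda n)^{(m-1)(n-1)}}.$$
As $\lambda\to\infty$, we have $G\sim\lambda^{(m-1)(n-1)}(mn)!/(m!^nn!^m)$. The first formula follows because Theorem 1 is uniform in $\lambda$.

For the second, expand
$$F_1(m,0)=-\frac34+\frac{67}{12m}-\frac{76}{3m^2}+O(m^{-3}).$$
Together with $F_0$ and symmetry, this determines every $c_{ab}(0)$ with $a+b\le3$. At $m=n$ and $\chi=0$, we get
$$\sum_{k<4}\frac{F_k}{n^k}=\frac12-\frac3{2n}+\frac{77}{12n^2}-\frac{205}{4n^3}+O(n^{-4}).$$
Stirling's series for $(n^2)!/n!^{2n}$ supplies the main factor and the further terms $-\frac16+\frac4{45n^2}+O(n^{-4})$ in the exponent. ∎
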